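# Local cohomology is universal, and its vanishing is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides whether a local cohomology module vanishes, even for cones over smooth projective varieties over $\mathbb Q$. This follows from a classification: over a ring $A$ of finite type over $\mathbb Z$ or a field, the $A$-modules arising as local cohomology of finitely generated $A$-algebras are exactly the recursively presented ones. We also obtain Gorenstein rings whose local cohomology has nonclosed support. In contrast, the support is always closed for complete intersections of prime characteristic.

## 1. Introduction

### Previous results

Huneke [Hu] asked when $H^i_{\mathfrak a}(M)$ vanishes, when it is finitely generated, when it is Artinian, and when it has finitely many associated primes.

*Vanishing.* When $M$ is a polynomial ring over a field, vanishing can be decided by algorithms of Lyubeznik [Ly] in characteristic $p$ and Walther [Wa] in characteristic $0$. For general finitely generated modules and for singular rings, no algorithm has been found; see the introduction of [Zh].

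*Finiteness.* Singh [Si] and Katzman [Ka] found examples with infinitely many associated primes. In 2026, Bhatt and Ma [BM] found normal domains whose local cohomology has nonclosed support, and a ring with $H^2_{\mathfrak a}(R)\cong\bigoplus_{r\ge1}\mathbb Z/r$. They ask whether local cohomology modules enjoy "some yet-to-be-articulated finiteness property".

*Complete intersections.* Hochster [Ho, Question 2] asked whether the support is closed for complete intersections. In characteristic $p$ this is known for hypersurfaces [HNB, KZ] and in codimension two [GZ].

### New results

Let $A$ be a Noetherian ring. An $A$-module is **recursively presented** if it is isomorphic to $A\otimes_\Lambda(F/\langle\rho\rangle)$, where

- $\Lambda=\mathbb Z[t_1,\dots,t_s]\to A$ is a ring map,
- $F$ is the free $\Lambda$-module on $e_0,e_1,\dots$, and
- $\rho\subset F$ is recursively enumerable.

Examples over $\mathbb Z$ are $\mathbb Q$, $\mathbb Q/\mathbb Z$, and $\bigoplus_{p\in\Pi}\mathbb Z/p$ for any recursively enumerable set $\Pi$ of primes.

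Fix the standard graded polynomial ring in twelve variables, and the ideal,
$$S=A[u_j,\ x_{ij}:1\le i,j\le3],\qquad I=(u_1,u_2,u_3).$$

**Theorem A.**

1. For every recursively presented $A$-module $N$ there is a finitely generated graded $S$-module $M$ such that $H^2_I(M)\cong N$, concentrated in degree $0$.
2. Let $A$ be of finite type over $\mathbb Z$ or over a field. Then every local cohomology module of a finitely generated module over a finitely generated $A$-algebra is recursively presented over $A$.

The trivial extension $R=S\ltimes M$ has $H^2_{IR}(R)\cong N$, so (1) also holds for rings. For the underlying $A$-modules in finite type, this answers the question of Bhatt and Ma: recursive presentability is a finiteness property of local cohomology, and there is no other restriction. The statement is analogous to Higman's embedding theorem for groups.

**Theorem B.** Let $A$ be $\mathbb Z$, $\mathbb Q$ or $\mathbb F_p$. No algorithm decides, from a finite presentation of a graded $S$-module $M$, whether $H^2_I(M)=0$. This problem is $\Pi^0_2$-complete, so it is strictly harder than the halting problem.

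For $A=\mathbb Z$ it is also undecidable whether $H^2_I(M)$ is finitely generated, whether it is Artinian, whether it has finitely many associated primes, and whether it has closed support.

Write $N^{\oplus\infty}$ for the direct sum of countably many copies of $N$.

**Theorem C.** Let $A=k[t_1,\dots,t_s]$ with $k$ a field and $s\ge0$. Let $N$ be recursively presented. Then $N^{\oplus\infty}\cong H^i_{\mathfrak a}(R)$ for some finitely generated $A$-algebra $R$, ideal $\mathfrak a$ and integer $i$. One can arrange either of the following:

1. $R$ is Gorenstein.
2. If $\operatorname{char}k=0$, then $R$ is the section ring of an ample line bundle on a smooth $k$-variety that is projective over $A$.

The vanishing of $H^i_{\mathfrak a}(R)$ is undecidable for Gorenstein algebras over any prime field, and for section rings of smooth projective $\mathbb Q$-varieties. So is the vanishing of $H^l(Y,\mathcal O_Y)$ for smooth quasi-projective $\mathbb Q$-varieties $Y$.

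Thus Walther's vanishing algorithm cannot be extended even to normal graded domains with an isolated singularity. Theorem C also gives Gorenstein rings over every field whose local cohomology has nonclosed support (Corollary 5). For complete intersections in characteristic $p$ the opposite holds.

**Theorem D.** Let $R$ be a quotient of a regular Noetherian ring of characteristic $p>0$ by a regular sequence. Then $\operatorname{Supp}H^i_{\mathfrak a}(R)$ is closed for every $\mathfrak a$ and $i$.

This answers Hochster's question in characteristic $p$, in every codimension.

### Method

The Segre shift in Theorem C comes from Reichelt, Saito and Walther [RSW], who showed that Lyubeznik numbers of a cone can depend on the projective embedding. They pass to the punctured cone and then take two steps.

1. They glue smooth pieces, so that a Mayer–Vietoris map produces linear algebra that cannot occur on a smooth projective variety.
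2. They take a Segre product with a factor whose cohomology lies in widely separated degrees. This moves the anomaly into a degree that local cohomology detects.

We apply the second step to coherent cohomology in place of constructible cohomology. In §3, whose construction resembles the first step, the gluing map is the transition table of a counter machine, and a Segre factor $\mathbb P^2$ isolates its cokernel. In §4 two further Segre products move this cokernel into a gap in the cohomology of a Gorenstein ring or of a smooth cone. Concentration in graded degree $0$ also occurs in the examples of [BM], where it comes from vanishing theorems on abelian surfaces.

The proof of Theorem D, in §5, is independent of the rest.

## 2. Presenting modules by counter machines

Put $V=A[z_1,z_2,z_3]$. For $\sigma\subset\{1,2,3\}$ put $V_\sigma=A[z_i:i\in\sigma]$.

**Proposition 1.** Every recursively presented $A$-module has the form
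$$N\cong V^b\big/\big(V_{\sigma_1}r_1+\dots+V_{\sigma_a}r_a\big)\tag{1}$$
for finitely many subsets $\sigma_\nu$ and vectors $r_\nu\in V^b$. These data can be computed from a program enumerating $\rho$.

A *counter machine* has finitely many counters with values in $\mathbb N$. It has finitely many states, including a start state and a halting state $h$. Each state $q\ne h$ carries one instruction, of one of two kinds:

- $(+)$ Add $1$ to counter $i$ and go to $q'$.
- $(-)$ If counter $i$ is positive, subtract $1$ and go to $q'$. Otherwise go to $q''$.

A *configuration* is a state together with values of the counters. The machine *computes* $g:\mathbb N\to\mathbb N$ if, started with counters $(n,0,\dots,0)$, it halts with counters $(g(n),0,\dots,0)$. It is *mortal* if it reaches $h$ from every configuration, including those that occur in no such computation.

The next lemma is Minsky's simulation [Mi]. We include the proof because we need mortality.

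**Lemma 2.** Every primitive recursive function $g:\mathbb N\to\mathbb N$ is computed by a mortal machine with three counters. The machine can be constructed from a primitive recursive definition of $g$.

*Proof.* To *drain* a counter is to run a loop that subtracts $1$ from it on each pass and exits when it is zero. If the body of the loop is mortal and does not touch that counter, the loop is mortal. Finitely many mortal routines joined without cycles form a mortal routine.

*Step 1: any number of counters.* By [MR], $g$ is computed by a program built from $c:=0$, $c:=c+1$, $c:=c'$, concatenation, and "repeat $P$ as many times as the current value of $c$".

Clearing and copying are done by draining, with a scratch counter. For repetition, copy $c$ to a fresh counter and drain that counter with body $P$. At the end, move the answer to the first counter and clear the others. This gives a mortal machine with, say, $w$ counters.

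*Step 2: three counters $\alpha,\beta,\gamma$.* For each prime $p$ we use two routines.

- *Multiplication.* Drain $\alpha$ into $\beta$. Then drain $\beta$, adding $p$ to $\alpha$ on each pass.
- *Division.* Drain $\alpha$ into $\beta$, recording the number of passes modulo $p$ in the state. Then drain $\beta$. If the recorded residue is $0$, add $1$ to $\alpha$ on every $p$-th pass; otherwise add $1$ on every pass. The two cases have different exits.

When entered with $\beta=0$, the first routine multiplies $\alpha$ by $p$. The second tests whether $p\mid\alpha$, and divides if so. From any internal configuration, both routines terminate with $\beta=0$.

Let $p_1=2,p_2,\dots,p_w$ be distinct primes. Represent the $i$-th counter of Step 1 by the exponent of $p_i$ in $\alpha$, and simulate its instructions by these routines. Before each simulated instruction, leave the simulation if $\alpha=0$.

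From any configuration, the current routine ends with $\beta=0$. After that, the simulation either stops or follows a run of the mortal machine of Step 1. So the simulation is mortal.

Before the simulation, drain $\alpha$ into $\gamma$, add $1$ to $\alpha$, and drain $\gamma$ while doubling $\alpha$. This replaces $n$ by $2^n$.

After the simulation, halve $\alpha$ and add $1$ to $\gamma$ for as long as $\alpha$ is positive and even. Every full pass of this loop decreases $\alpha$, so the loop is mortal. Finally clear $\alpha$ and drain $\gamma$ into $\alpha$. This replaces $2^{g(n)}$ by $g(n)$. ∎

*Proof of Proposition 1.* List the elements of $F$ computably and without repetition as $f_0=0,f_1,f_2,\dots$. The $\Lambda$-module $F/\langle\rho\rangle$ has generators $y_0,y_1,\dots$, with $y_n\mapsto f_n$, and the defining relations

- $y_n+y_{n'}-y_{n''}$, whenever $f_n+f_{n'}=f_{n''}$;
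- $t_iy_n-y_{n'}$, whenever $t_if_n=f_{n'}$;
- $y_n$, whenever $f_n\in\rho\cup\{0\}$.

These are $s+2$ families. Each is indexed by a recursively enumerable set of tuples containing the zero tuple. Such a set is the range of a tuple of primitive recursive functions: send the code of a pair (tuple, time) to that tuple if it has been listed by that time, and to the zero tuple otherwise.

So $N$ is the quotient of $\bigoplus_nAy_n$ by finitely many families of the form
$$c_1y_{g_1(n)}+\dots+c_\ell y_{g_\ell(n)}\qquad(n\in\mathbb N),\tag{2}$$
with fixed $c_\mu\in A$ and primitive recursive $g_\mu$.

For each function that occurs, take the machine of Lemma 2. Let these machines share the state $h$ and no other state. Let $V^b$ have one basis vector $\varepsilon_q$ for each state $q$. The elements $z_1^{n_1}z_2^{n_2}z_3^{n_3}\varepsilon_q$ form an $A$-basis of $V^b$, indexed by the configurations. Divide by the following $A$-submodules:

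- $V(\varepsilon_q-z_i\varepsilon_{q'})$, for each instruction $(+)$;
- $V(z_i\varepsilon_q-\varepsilon_{q'})$ and $V_{\{1,2,3\}\setminus\{i\}}(\varepsilon_q-\varepsilon_{q''})$, for each instruction $(-)$;
- $Vz_2\varepsilon_h$ and $Vz_3\varepsilon_h$.

This identifies each nonhalting configuration with its successor, and kills the halting configurations with $(n_2,n_3)\neq(0,0)$.

By mortality, the quotient is generated by the classes $y_n:=z_1^n\varepsilon_h$. It is free on them. Indeed, send a configuration to $y_n$ if its run ends at $(h;n,0,0)$, and to $0$ if it ends elsewhere. This map to $\bigoplus_n Ay_n$ kills all the relations.

Finally, for each family (2), also divide by $V_{\{1\}}(c_1\varepsilon_{q_1}+\dots+c_\ell\varepsilon_{q_\ell})$, where $q_\mu$ is the start state of the machine for $g_\mu$. The class of $z_1^n\varepsilon_{q_\mu}$ is $y_{g_\mu(n)}$, so this imposes exactly (2). Every step is effective. ∎

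## 3. Gluing along a Segre cone

**Proposition 3.** Every module $N$ of the form (1) is isomorphic to $H^2_I(M)$, concentrated in degree $0$, for a finitely generated graded $S$-module $M$.

*Proof.* For $\sigma\subset\{1,2,3\}$ consider the polynomial ring
$$B_\sigma=V_\sigma[u_j,\ x_{ij}: i\notin\sigma,\ 1\le j\le 3],$$
with $V_\sigma$ in degree $0$. It is a graded $S$-algebra via $x_{ij}\mapsto z_iu_j$ for $i\in\sigma$. Put $C=B_{\{1,2,3\}}=V[u_1,u_2,u_3]$. The substitution $x_{ij}\mapsto z_iu_j$ gives maps of $S$-algebras $B_\sigma\to C$. We use two facts.

(a) $H^l_I(B_\sigma)=0$ for $l\le2$, because $u_1,u_2,u_3$ are variables of $B_\sigma$.

(b) $S\to B_\sigma$ becomes surjective after inverting any $u_j$, because $z_i=x_{ij}/u_j$ for $i\in\sigma$.

Define a graded $S$-linear map
$$\psi:\ B:=\bigoplus_{\nu=1}^aB_{\sigma_\nu}\ \oplus\ \big(C(-1)^b\big)^3\longrightarrow C^b,\qquad (\phi_\nu;\,v_1,v_2,v_3)\longmapsto\sum_\nu\phi_\nu r_\nu+\sum_ju_jv_j .$$
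We have $C/IC=V$, and the image of $B_\sigma$ in $V$ is $V_\sigma$. Hence $\operatorname{coker}\psi=N$, concentrated in degree $0$.

Let $K=\ker\psi$ and $D=\operatorname{im}\psi$. Apply (a) to the sequences
$$0\to K\to B\to D\to0,\qquad 0\to D\to C^b\to N\to0 .$$
This gives
$$H^2_I(K)\cong H^1_I(D)\cong H^0_I(N)=N.$$

The module $K$ need not be finitely generated over $S$. Let $B'\subset B$ be the $S$-submodule generated by the elements $1$ of the $a+3b$ summands, and put $M=K\cap B'$. Then $M$ is graded and finitely generated.

By (b), $B/B'$ is $I$-power torsion, and hence so is its submodule $K/M$. Therefore $H^l_I(K/M)=0$ for $l\ge1$, and $H^2_I(M)\cong H^2_I(K)\cong N$. ∎

Geometrically, away from $V(I)$ the schemes $\operatorname{Spec}B_\sigma$ are closed subschemes of $\mathbb A^{12}_A\setminus V(I)$, smooth over $A$. They all contain the punctured cone over the chart $\mathbb A^3\times\mathbb P^2$ of the Segre variety $\mathbb P^3\times\mathbb P^2$. The sheaf of $M$ is obtained by gluing trivial bundles on these pieces along that cone, using $\psi$.

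*Proof of Theorem A.* Part (1) follows from Propositions 1 and 3.

For (2), we may assume that the algebra is a polynomial ring over $A$. There is a finitely generated $\mathbb Z$-algebra $A_1$, with a flat map $A_1\to A$, over which the module and the ideal are defined. If $A$ is of finite type over $\mathbb Z$, take $A_1=A$. If $A$ is of finite type over a field $k$, choose a finitely generated subring $k_1\subset k$ containing all coefficients involved. Then $A=A_1\otimes_{k_1}k$ for a model $A_1$, and $k$ is flat over $k_1$.

By flat base change we may assume $A=A_1$, a quotient of some $\Lambda$.

Elements of the Čech complex are now named by finite expressions in integer polynomials. An equality between two such elements has a finite witness, which can be found by search. So we can enumerate the cocycles $c_0,c_1,\dots$ of the given degree. We can also enumerate all $\sum\lambda_ne_n\in F$ for which $\sum\lambda_nc_n$ is a coboundary. This is a recursive presentation. ∎

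*Proof of Theorem B.* The module in Proposition 3 is
$$M=\ker(S^{a+3b}\to C^b)\,/\,\ker(S^{a+3b}\to B).$$
Both kernels can be computed with Gröbner bases, by eliminating the $z_i$. So a finite presentation of $M$ can be computed from a program enumerating the relations of $N$.

Given a Turing machine, let $N$ have generators $e_n$, and the relation $e_n=0$ whenever the machine halts on input $n$. Then $H^2_I(M)=0$ if and only if the machine halts on every input. That problem is $\Pi^0_2$-complete. Conversely, vanishing says that every enumerated cocycle is a coboundary, which is a $\Pi^0_2$ condition.

For the last assertion, start with $\bigoplus_p\mathbb Z/p$, summed over all primes. Add relations killing all generators if a given machine halts. If it halts, then $N=0$ has all four properties. Otherwise $N=\bigoplus_p\mathbb Z/p$ has none of them. The variables of $S$ act as zero, so it does not matter whether the properties are taken over $S$ or over $\mathbb Z$. ∎

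## 4. Shifting into a gap: proof of Theorem C

Let $A=k[t_1,\dots,t_s]$, and let $M$ be given by Theorem A. Put
$$U_1=\operatorname{Spec}S\setminus V(I),\qquad d=\dim S,\qquad m=2d+6 .$$
Quasi-coherent cohomology on $U_1$ vanishes above degree $2$, and $H^1(U_1,M)=N$. We use the same symbol for a module and its sheaf. Unmarked tensor products and products are over $k$.

### The auxiliary factor

Let $Q$ be the Segre coordinate ring of $\mathbb P^m\times\mathbb P^m$. It is Gorenstein, because the two factors have the same dimension. Let $U_2\subset\operatorname{Spec}Q$ be the part of the punctured cone lying over $\mathbb A^m\times\mathbb P^m$. Put
$$G=\bigoplus_{e\in\mathbb Z}H^0\big(\mathbb P^m\times\mathbb P^m,\ \mathcal O(e-1)\boxtimes\Omega^2(e)\big).$$

For $0<q<m$, Bott's formula says that $H^l(\mathbb P^m,\Omega^q(e))$ is nonzero exactly in these cases:

- $l=0$ and $e>q$;
- $l=q$ and $e=0$, where it equals $k$;
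- $l=m$ and $e<q-m$.

The sheaf $\mathcal O(-1)$ has no cohomology. By the Künneth formula, $\mathcal O(e-1)\boxtimes\Omega^2(e)$ therefore has no cohomology in degrees $1,\dots,2m-1$, for any $e$. So $G$ is a maximal Cohen–Macaulay (MCM) $Q$-module.

The dual $G^*$ corresponds to the bundle $\mathcal O(1)\boxtimes\Omega^{m-2}(m+1)$. Cohomology on $U_2$ is the sum, over all twists, of cohomology on $\mathbb A^m\times\mathbb P^m$. It is therefore confined to the following degrees.

| Sheaf on $U_2$ | Degrees |
|---|---|
| $\mathcal O$ | $0,\ m$ |
| $G$ | $0,\ 2,\ m$ |
| $G^*$ | $0,\ m-2,\ m$ |

Moreover, $H^2(U_2,G)\cong H^0(\mathbb A^m,\mathcal O)$ has countably infinite dimension.

Let $T=S\otimes Q$, a Gorenstein ring. Let $U=U_1\times U_2$, a smooth, geometrically integral open subset of $\operatorname{Spec}T$. The Künneth formula gives
$$H^l(U,\mathcal O)=0\quad(3\le l<m),\qquad H^3(U,M\otimes G)\cong N^{\oplus\infty}.\tag{3}$$

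**Lemma 4.** Put $j=d+3$. There is an MCM $T$-module $X$ such that
$$H^j(U,X)\cong N^{\oplus\infty},\qquad H^j(U,\mathcal O)=H^j(U,X^*)=0,$$
where $X^*=\operatorname{Hom}_T(X,T)$.

*Proof.* Choose an exact sequence
$$0\to X\to F_{d-1}\to\dots\to F_0\to M\otimes G\to0$$
with each $F_i$ finite free over $T$.

Since $\operatorname{pd}_SM\le d$, the module $M\otimes G$ has a resolution of length at most $d$ by MCM $T$-modules. Its depth at any prime $\mathfrak p$ is thus at least $\dim T_{\mathfrak p}-d$. By the depth lemma, $X$ is MCM. Dimension shifting and (3) give the assertions about $X$ and $\mathcal O$.

Since $X$ and $G$ are MCM over Gorenstein rings, dualizing gives a triangle
$$\Delta\to F_\bullet^*\to X^*[1-d]\to,\qquad \Delta=\mathrm{RHom}_S(M,S)\otimes G^*,$$
with $F_\bullet^*$ in degrees $0,\dots,d-1$. Hence there is an exact sequence
$$H^{j+d-1}(U,F^*_\bullet)\to H^j(U,X^*)\to H^{j+d}(U,\Delta).$$

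The left term vanishes, because $H^l(U,\mathcal O)=0$ for $j\le l\le j+d-1=2d+2$.

The complex $R\Gamma(U_1,\mathrm{RHom}_S(M,S))$ has cohomology only in degrees $0,\dots,d+2$. By the table, $H^l(U,\Delta)=0$ for $d+2<l<m-2=2d+4$. Since $j+d=2d+3$, the right term vanishes too. ∎

### Gorenstein rings

The ring $R_1=T\ltimes X$ is Cohen–Macaulay, with canonical module $\omega=\operatorname{Hom}_T(R_1,T)$. The trivial extension of a Cohen–Macaulay ring by a canonical module is Gorenstein [Re]. So $R=R_1\ltimes\omega$ is Gorenstein.

As a $T$-module, $R=T\oplus X\oplus T\oplus X^*$. Let $\mathfrak a$ be the extension to $R$ of an ideal defining the complement of $U$. By Lemma 4,
$$H^{j+1}_{\mathfrak a}(R)=H^j(U,R)\cong N^{\oplus\infty}.$$
This proves (1).

### Smooth varieties

Now let $\operatorname{char}k=0$. Since $U$ is smooth, $X|_U$ is a vector bundle. Add trivial summands to obtain a bundle $E$ of rank $r>\dim U$. We still have $H^j(U,E)\cong N^{\oplus\infty}$.

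Let $\pi:P\to U$ be the projective bundle with $\pi_*\mathcal O(1)=E^\vee$, and put $L=\omega_\pi^{-1}(1)$. Relative duality gives
$$R\pi_*L^{-1}=E[1-r].$$
The bundle $L$ is very ample relative to $U$, and $U$ is quasi-affine, so $L$ is very ample on $P$. By Bertini's theorem, some section of $L$ has a smooth, geometrically integral zero scheme $Y$.

Put $l=j+r-2$. Then $l>\dim U$, so $H^l(P,\mathcal O)=H^{l+1}(P,\mathcal O)=0$. The sequence $0\to L^{-1}\to\mathcal O_P\to\mathcal O_Y\to0$ gives
$$H^l(Y,\mathcal O_Y)\cong H^{l+1}(P,L^{-1})\cong H^j(U,E)\cong N^{\oplus\infty}.\tag{4}$$

### Smooth cones

By resolution of singularities, $Y$ is open in a smooth $k$-variety $\overline Y$ that is projective over $A$. Let $\mathcal H$ be very ample on $\overline Y$ over $A$. We do not control the cohomology of $\mathcal H^e|_Y$ for $e\neq0$, so we remove it with one more Segre product.

Put $n=\dim Y$. Then $l\le n$, since $j\le\dim U$. Let $Z=Z_1\times\mathbb P^{n+1}$, where $Z_1\subset\mathbb P^{n+2}$ is the Fermat hypersurface of degree $n+3$. The canonical bundle of $Z_1$ is trivial. So the cohomology of $\mathcal O_Z(e,e)$ is confined to

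- degree $0$, if $e>0$;
- degrees $0$ and $n+1$, if $e=0$, and then $H^{n+1}(Z,\mathcal O)=k$;
- degree $2n+2$, if $e<0$.

Put $\mathcal L=\mathcal H\boxtimes\mathcal O_Z(1,1)$. In the Künneth decomposition of $H^{l+n+1}(Y\times Z,\mathcal L^e)$, the degree on $Z$ lies between $1$ and $2n+1$. Hence
$$\bigoplus_{e\in\mathbb Z}H^{l+n+1}(Y\times Z,\mathcal L^e)=H^l(Y,\mathcal O_Y).$$

Let $R=\bigoplus_{e\ge0}H^0(\overline Y\times Z,\mathcal L^e)$. Let $\mathfrak a$ be generated by the sections of positive degree that vanish on the complement of $Y\times Z$. Then $\operatorname{Spec}R\setminus V(\mathfrak a)$ is the $\mathbb G_m$-bundle of $\mathcal L$ over $Y\times Z$. So the sum above is $H^{l+n+2}_{\mathfrak a}(R)$. Together with (4), this proves (2).

### Effectivity

Suppose $A=k$ is a prime field. Syzygies, duals and trivial extensions are computable. Over $\mathbb Q$, one finds $Y$ by testing sections until one works. Resolution of singularities is constructive [BiM], and the section ring is the normalization of a homogeneous coordinate ring.

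Since $N^{\oplus\infty}=0$ if and only if $N=0$, the reduction in Theorem B gives the three undecidability statements. This completes the proof of Theorem C. ∎

**Corollary 5.** Over every field $k$ there is a finitely generated Gorenstein algebra with a local cohomology module of nonclosed support.

*Proof.* Apply Theorem C(1) to $A=k[t]$ and $N=\bigoplus_{n\ge1}k[t]/(t^n-1)$. Every element of $H=H^i_{\mathfrak a}(R)$ is killed by some $t^n-1$. So every prime in $\operatorname{Supp}H$ contains some $t^n-1$.

If the support were closed, it would have finitely many minimal primes, and one $t^n-1$ would lie in all of them. Then $N[1/(t^n-1)]=0$. This is false, because $\bar k$ contains infinitely many roots of unity. ∎

## 5. Complete intersections: proof of Theorem D

In this section $S$ is any regular Noetherian ring of characteristic $p$, and tensor products are over $S$. Let $R=S/(f)$ for a regular sequence $f=f_1,\dots,f_c$.

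Write $K(f)$ for the Koszul complex in cohomological degrees $0,\dots,c$, so that $K(f)\simeq R[-c]$. For a complex $W$, put $H^l(f;W)=H^l(K(f)\otimes W)$.

As in [GZ], we work with Koszul cohomology. As in [HNB, KZ], we propagate a finite condition by Frobenius. The new step is to truncate the whole complex $R\Gamma_{\mathfrak a}(S)$. The following dual form of Koszul rigidity then turns vanishing in one degree into vanishing in all higher degrees.

**Lemma 6.** Let $W$ be a complex whose cohomology is $(f)$-power torsion and vanishes above degree $j$. If $H^j(f;W)=0$, then $H^l(f;W)=0$ for all $l\ge j$.

*Proof.* We use induction on $c$. The case $c=0$ is clear. For $f'=f_1,\dots,f_{c-1}$ there are exact sequences
$$H^{l-1}(f';W)\to H^l(f;W)\to H^l(f';W)\xrightarrow{\pm f_c}H^l(f';W).$$
Taking $l=j$ shows that $f_c$ is injective on $H^j(f';W)$. This module is $f_c$-power torsion, so it is zero. By induction, $H^l(f';W)=0$ for all $l\ge j$. The sequence then gives $H^l(f;W)=0$ for $l>j$. ∎

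*Proof of Theorem D.* Let $g=g_1,\dots,g_w$ generate the preimage of $\mathfrak a$ in $S$, and put $j=i+c$. The Čech complex of $g$ is $\check C=\varinjlim_nK(g^{p^n})$. Put
$$W_n=\tau_{\le j}K(g^{p^n}),\qquad W=\varinjlim W_n=\tau_{\le j}\check C,$$
$$X_n=K(f)\otimes W_n,\qquad X=\varinjlim X_n=K(f)\otimes W .$$

Frobenius pullback $\Phi$ is exact, by Kunz's theorem [Ku]. So $\Phi^n$ carries the map $W_0\to W_e$ to the map $W_n\to W_{n+e}$.

The complex $K(f)\otimes\tau_{>j}\check C$ has no cohomology in degrees $\le j$. Therefore
$$H^j(X)=H^j(f;\check C)=H^i_{\mathfrak a}(R).$$

Suppose $H^j(X)_{\mathfrak p}=0$ for a prime $\mathfrak p$ of $S$. We must show that $H^j(X)$ vanishes on a neighbourhood of $\mathfrak p$. Since $(f)\subset(g)$, Lemma 6 applies to $W_{\mathfrak p}$ and gives
$$H^l(X_{\mathfrak p})=0\quad\text{for all }l\ge j.\tag{5}$$

*A finite certificate.* Choose a quasi-isomorphism $L\to X_0$, with $L$ a bounded above complex of finite free modules. Let $L^{\ge j}\subset L$ be the subcomplex of terms of degree at least $j$, and let $L^{<j}$ be the quotient.

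The complex $L^{\ge j}$ is bounded, with finite free terms in degrees $\ge j$. By (5), the map $L^{\ge j}\to X_{\mathfrak p}$ is null-homotopic. A homotopy consists of finitely many elements satisfying finitely many equations. So there are $e\ge0$ and $s\notin\mathfrak p$ such that $L^{\ge j}\to X_e$ is null-homotopic over $S_s$.

Replace $S$ by $S_s$. Then $X_0\to X_e$ factors through $L^{<j}$ in the derived category.

*Propagation.* Let $n\ge 0$ and $q=p^n$. Applying $\Phi^n$, we see that
$$K(f^q)\otimes W_n\to K(f^q)\otimes W_{n+e}$$
factors through $\Phi^nL^{<j}$.

Now apply $R\otimes^{\mathbf L}-$. The complex $R\otimes K(f^q)$ has zero differentials, so it has $R[-c]\simeq K(f)$ as a direct summand. It follows that $X_n\to X_{n+e}$ factors through $R\otimes\Phi^nL^{<j}$, which lies in degrees less than $j$.

So $H^j(X_n)\to H^j(X_{n+e})$ is zero for every $n$. Hence $H^j(X)=0$ over $S_s$, and the complement of the support is open. ∎

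## 6. What is not settled

Theorem C concerns vanishing in a prescribed degree. It does not settle Walther's problem [Wa] of computing the largest nonvanishing degree over a singular ring. Theorem D leaves Hochster's question open in characteristic $0$ and in mixed characteristic. We have not tried to minimize dimensions, and the examples of [BM] are much smaller than ours.
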